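# Noncommutative resolutions force rational singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a noetherian normal domain with a finitely generated faithful module whose endomorphism ring has finite global dimension. We prove, in every dimension and characteristic, that $\mathbf R\Gamma(Y,\mathcal O_Y)=R$ for every resolution of singularities $Y\to\operatorname{Spec}R$. If $R$ contains $\mathbb Q$, then $R$ is Cohen–Macaulay with rational singularities, and the endomorphism ring may be replaced by any faithful module-finite algebra of finite global dimension. This answers questions of Stafford–Van den Bergh and of Dao–Iyama–Takahashi–Vial. The Cohen–Macaulay conclusion fails in every positive characteristic. The method also proves that the cohomology of the structure sheaf is a proper birational invariant of regular schemes, as asked by Chatzistamatiou and Rülling.

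## 1. Introduction

A *noncommutative resolution* (NCR) of a commutative noetherian ring $R$ is a ring $\operatorname{End}_R(M)$ of finite global dimension, where $M$ is finitely generated and faithful [DITV]. Reduced curve singularities always have one [Leu]. Doherty, Faber and Ingalls [DoFI] computed global dimensions and centres of such rings for simple curve singularities.

In higher dimension, the basic problem is what the existence of an NCR says about $R$. Stafford and Van den Bergh [SV, Question 5.2], for maximal Cohen–Macaulay $M$, and Dao, Iyama, Takahashi and Vial [DITV, Question 3.1], for general $M$, asked whether a normal $R$ must have rational singularities. Dao, Faber and Ingalls [DFI, Question 1.3] asked more generally about the centre of a ring of finite global dimension that is finite over its centre.

The best previous results that I know are these.

* Over an algebraically closed field of characteristic zero, the centre of a finitely generated *homologically homogeneous* algebra has rational singularities [SV, Theorem 1.1]. See [IY] for a log terminal refinement. This covers noncommutative *crepant* resolutions.
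* An excellent henselian normal surface singularity with algebraically closed residue field has an NCR if and only if it is rational [DITV, Corollary 3.3]. Non-normal surfaces are treated in [DFI].
* A standard graded normal algebra over a subfield of $\mathbb C$ with an NCR has rational singularities, provided it is Cohen–Macaulay and has rational singularities away from the vertex [DITV, Theorem 3.11].

We answer the question in general. A *modification* is a proper birational morphism of integral schemes, and a *resolution* is a modification with regular source.

**Theorem A.** *Let $R$ be a noetherian normal domain with fraction field $K$. Let $\Lambda$ be a module-finite $R$-algebra of finite global dimension. Assume:*

$(*)$ *$\Lambda_K=\Lambda\otimes_RK$ has a simple module $S$ such that $\dim_K\operatorname{End}_{\Lambda_K}(S)$ is invertible in $R$.*

*Then:*

1. *For every resolution $Y\to\operatorname{Spec}R$, the map $R\to\mathbf R\Gamma(Y,\mathcal O_Y)$ is an isomorphism.*
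2. *For every modification $Y\to\operatorname{Spec}R$, this map splits in $D(R)$.*
3. *The completions of the local rings of $R$ are normal.*
4. *If $\mathbb Q\subset R$, these completions have rational singularities and $R$ is Cohen–Macaulay.*
5. *If $R$ is Cohen–Macaulay, its local rings are pseudo-rational. The Cohen–Macaulay hypothesis holds whenever $\Lambda$ is a maximal Cohen–Macaulay $R$-module.*

Condition $(*)$ holds **for every NCR in every characteristic**, since then $\Lambda_K$ is a matrix algebra over $K$. It also holds **for every faithful $\Lambda$ when $\mathbb Q\subset R$**. Some such condition is needed in positive characteristic [SV, §5].

Part (1) comes from a vanishing theorem that applies at every prime of $R$. For a prime $\mathfrak q$, and finite length right and left $\Lambda_{\mathfrak q}$-modules $N'$ and $N$, put
$$\chi(N',N)=\sum_j(-1)^j\operatorname{length}_{R_{\mathfrak q}}\operatorname{Tor}_j^{\Lambda_{\mathfrak q}}(N',N).$$

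**Theorem B.** *Let $R$ be any noetherian ring and $\Lambda$ a module-finite $R$-algebra of finite global dimension. Let $\mathfrak q$ be a prime of $R$ and $Y\to\operatorname{Spec}R/\mathfrak q$ a resolution. Then every integer $\chi(N',N)$ annihilates $H^i(Y,\mathcal O_Y)$ for all $i>0$.*

**Corollary C.** *Let $R$ be a quasi-excellent $\mathbb Q$-algebra.*

1. *Suppose $R$ has a module-finite algebra of finite global dimension with full support. Then the normalization of $R_{\rm red}$ has rational singularities. In particular, this holds if $R$ is the centre of a ring of finite global dimension that is finite over $R$.*
2. *Suppose $R$ is a normal domain with an NCR given by a torsion-free module. Then the normalization of every codimension two component of $\operatorname{Sing}R$ also has rational singularities.*

Part (2) is false in codimension three (Section 5). The next result shows that the Cohen–Macaulay conclusion of Theorem A(4) needs characteristic zero.

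**Theorem D.** *Let $X$ be a smooth connected affine variety of dimension $n\ge2$ over an algebraically closed field $k$. Then every symmetric power $X^d/\mathfrak S_d$ has an NCR, and so satisfies (1)–(3) of Theorem A. Consequently, in every positive characteristic there are normal varieties with an NCR that are not Cohen–Macaulay.*

For $\Lambda=R$, Theorem A(1) is the vanishing theorem of Chatzistamatiou and Rülling [CR2, Theorem 1.1], without their hypotheses of projectivity and excellence. The same method answers the second question at the end of the introduction of [CR2].

**Theorem E.** *Let $f:X\to T$ and $g:Y\to T$ be morphisms of separated noetherian schemes, with $X$ and $Y$ regular and integral. If there are modifications $V\to X$ and $V\to Y$ over $T$, then $\mathbf Rf_*\mathcal O_X\cong\mathbf Rg_*\mathcal O_Y$.*

This was proved for varieties over a perfect field in [CR1], and for smooth schemes over an excellent Dedekind domain in [Am]. Related statements appear in the preprint [Ko2], which we do not use.

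**Method.** A class $\alpha\in H^i(Y,\mathcal O_Y)$ acts on a certain perfect complex of $\Lambda$-modules. We pull this complex back to $Y$ and compute the trace of $\alpha$ twice. The trace is zero because $\alpha$ raises degrees. It can also be computed on $Y\times_RY$, where only the diagonal contributes, and the result is $\chi\cdot\alpha$.

The principle that non-dominant correspondences do not contribute is taken from [CR1, CR2]. The splitting statement is modelled on work of Kovács and Bhatt [Ko1, Bh].

**Conventions.** Schemes are noetherian and separated. A normal quasi-excellent domain containing $\mathbb Q$ has *rational singularities* if $H^i(Y,\mathcal O_Y)=0$ for $i>0$ on a resolution $Y$. Such resolutions exist by Hironaka and Temkin [Te].

The global dimension of a module-finite algebra is the supremum of the projective dimensions of its simple modules. Its finiteness passes to localizations and completions [DITV, proof of Lemma 3.5].

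Derived categories carry their usual stable $\infty$-categorical enhancements. We use two standard facts about derived fibre products. First, base change and the projection formula hold without flatness [BFN, Proposition 3.10]. Second, the heart of the quasi-coherent derived category is the category of quasi-coherent sheaves on the ordinary fibre product.

## 2. Traces on a regular scheme

In this section $Y$ is a regular integral scheme with generic point $\eta$. Every $Q\in D^b_{\rm coh}(Y)$ is perfect and is represented by a bounded complex of vector bundles. The alternating sum of the traces defines a morphism $\mathbf R\mathcal End(Q)\to\mathcal O_Y$.

Hence a morphism $u:C\otimes^{\mathbf L}Q\to Q$, with $C\in D(Y)$, has a trace $\operatorname{Tr}(u):C\to\mathcal O_Y$. Taking $C=\mathcal O_Y[-i]$, a morphism $\varphi:Q\to Q[i]$ has a trace $\operatorname{Tr}(\varphi)\in H^i(Y,\mathcal O_Y)$.

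The following additivity statement is standard; compare [Il, V.3.7].

**Lemma 2.1.** *Suppose $Q$ has a finite filtration with perfect graded pieces, and $u:C\otimes^{\mathbf L}Q\to Q$ is a morphism of filtered objects. Then $\operatorname{Tr}(u)=\sum_j\operatorname{Tr}(\operatorname{gr}^ju)$.*

*Proof.* Using mapping cylinders, represent $Q$ by a bounded complex of vector bundles with a degreewise split filtration. Then $u$ corresponds to a morphism from $C$ to the subcomplex of $\mathcal End(Q)$ consisting of filtration-preserving maps. On this subcomplex, the assertion is the formula for the trace of a block triangular matrix. ∎

**Lemma 2.2.** *Let $g:V\to Y$ be proper, with $V$ integral and birational onto its image $W$. Let $\mathcal E\in D^b_{\rm coh}(V)$ have cohomology in degrees $\le0$. Then a morphism $\mathbf Rg_*\mathcal E\to\mathcal O_Y$ that vanishes at $\eta$ is zero. In particular, if $W\ne Y$, every morphism $\mathbf Rg_*\mathcal E\to\mathcal O_Y$ is zero.*

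*Proof.* Let $v\in V$ lie over $y\neq\eta$. The dimension inequality gives
$$\operatorname{trdeg}_{\kappa(y)}\kappa(v)\le\dim\mathcal O_{W,y}-\dim\mathcal O_{V,v}.$$
If $W\ne Y$, then $\dim\mathcal O_{W,y}<\dim\mathcal O_{Y,y}$. If $W=Y$, then $\dim\mathcal O_{V,v}\ge1$. In both cases, $\dim g^{-1}(y)<\dim\mathcal O_{Y,y}$.

So for $j>0$, the sheaf $\mathcal H^j=R^jg_*\mathcal E$ is supported in codimension greater than $j$. Since $Y$ is regular, $\mathcal Ext^a(\mathcal H^j,\mathcal O_Y)=0$ for $a\le j$. Therefore $\operatorname{Ext}^j_Y(\mathcal H^j,\mathcal O_Y)=0$. This group also vanishes for $j<0$.

By the hyper-Ext spectral sequence, $\operatorname{Hom}(\mathbf Rg_*\mathcal E,\mathcal O_Y)$ embeds in $\operatorname{Hom}(\mathcal H^0,\mathcal O_Y)$. A map of sheaves into $\mathcal O_Y$ is determined at $\eta$. ∎

Let $g:V\to Y$ be proper and $P$ a bounded complex of vector bundles on $V$. The action of $\mathbf Rg_*\mathcal End(P)$ on $\mathbf Rg_*P$ has a trace
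$$\theta_{g,P}:\mathbf Rg_*\mathcal End(P)\longrightarrow\mathcal O_Y .$$
On $H^i$, it sends $\gamma:P\to P[i]$ to $\operatorname{Tr}(\mathbf Rg_*\gamma)$.

Now let $q:\mathcal Z\to Y$ be a derived scheme over $Y$ whose underlying ordinary scheme $Z$ is proper over $Y$. Call $\mathcal K\in D_{\rm qc}(\mathcal Z)$ *coherent* if it has finitely many nonzero cohomology sheaves, all coherent on $Z$. Then $\mathbf Rq_*\mathcal K$ is perfect.

A class $\beta\in H^i(\mathcal Z,\mathcal O_{\mathcal Z})$ is a morphism $\mathcal O_{\mathcal Z}\to\mathcal O_{\mathcal Z}[i]$. Tensoring gives $\beta_{\mathcal K}:\mathcal K\to\mathcal K[i]$. Put
$$t_\beta(\mathcal K)=\operatorname{Tr}(\mathbf Rq_*\beta_{\mathcal K})\in H^i(Y,\mathcal O_Y).$$

**Proposition 2.3.** *Let $\mathcal K$ be coherent.*

1. *If the support of $\mathcal K$ does not dominate $Y$, then $t_\beta(\mathcal K)=0$.*
2. *Suppose $Z$ has exactly one point $\zeta$ over $\eta$, and let $\Delta$ be its reduced closure. Then*
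$$t_\beta(\mathcal K)=\Big(\sum_j(-1)^j\operatorname{length}\mathcal H^j(\mathcal K)_\zeta\Big)\,t_\beta(\mathcal O_\Delta).$$

*Proof.* Tensoring with $\beta$ acts on any filtered object as a filtered morphism. By Lemma 2.1, $t_\beta$ is therefore additive on cofibre sequences, and
$$t_\beta(\mathcal K)=\sum_j(-1)^jt_\beta(\mathcal H^j\mathcal K).$$
By the projection formula, $\beta$ acts on sheaves on $Z$ through its restriction to $Z$. So we may assume $\mathcal Z=Z$ and regard $t_\beta$ as a homomorphism on the Grothendieck group $G_0(Z)$ of coherent sheaves.

(1) We use noetherian induction on the support. By dévissage, it suffices to show the following: every integral closed $Z_0\subset Z$ with $W:=q(Z_0)\neq Y$ carries a coherent complex of generic rank one on which $t_\beta$ vanishes.

Chow's lemma and flattening by blowing up [RG, I.5.2.2] give modifications $f:Z'\to Z_0$ and $W'\to W$, together with a flat projective morphism $h:Z'\to W'$ over $W$. Let $g:W'\to Y$ be the composite. For a sufficiently $h$-ample line bundle $\mathcal L$, the complex $E=\mathbf Rh_*\mathcal L$ is a vector bundle.

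The complex $\mathcal F=\mathbf Rf_*\mathcal L$ has generic rank one on $Z_0$, and $\mathbf Rq_*\mathcal F=\mathbf Rg_*E$. By the projection formula, $\mathbf Rq_*\beta_{\mathcal F}=\mathbf Rg_*\gamma$, where
$$\gamma=\mathbf Rh_*\big((f^*\beta)_{\mathcal L}\big):E\to E[i].$$
Thus $t_\beta(\mathcal F)=\theta_{g,E}(\gamma)$. But $\theta_{g,E}=0$ by Lemma 2.2, applied to the sheaf $\mathcal End(E)$.

(2) Let $m$ be the alternating sum of lengths. Then $[\mathcal K]-m[\mathcal O_\Delta]$ is an integer combination of classes of sheaves whose supports miss $\zeta$. Apply (1). ∎

## 3. Proof of Theorem B

Since $\chi$ is biadditive, we may assume that $N$ and $N'$ are simple. They are then annihilated by $\mathfrak q$. Choose finitely generated left and right $\Lambda/\mathfrak q\Lambda$-modules $L$ and $L'$ with $L_{\mathfrak q}=N$ and $L'_{\mathfrak q}=N'$. Using ordinary tensor products, put
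$$F=L\otimes_R\mathcal O_Y,\qquad G=L'\otimes_R\mathcal O_Y.$$
These are coherent sheaves on $Y$ with a left and a right action of $\Lambda$. Their generic stalks are $N$ and $N'$.

The complex $P=\mathbf R\Gamma(Y,F)\in D(\Lambda)$ has bounded, finitely generated cohomology. As $\Lambda$ has finite global dimension, we may take $P$ to be a bounded complex of finitely generated projective $\Lambda$-modules. Then
$$Q=G\otimes_\Lambda P$$
is a bounded complex of coherent sheaves on $Y$, hence perfect.

Fix $\alpha\in H^i(Y,\mathcal O_Y)$ with $i>0$. Tensoring with $\alpha$ gives a $\Lambda$-linear morphism $F\to F[i]$. This induces $\alpha_P:P\to P[i]$ in $D(\Lambda)$, and then $\alpha_Q=1\otimes\alpha_P:Q\to Q[i]$.

**Step 1: $\operatorname{Tr}(\alpha_Q)=0$.**

Since $P$ is a bounded complex of projectives, $\alpha_P$ is represented by a chain map. Its components are maps $P^j\to P^{j+i}$. Thus $\alpha_Q$ preserves the filtration of $Q$ by the subcomplexes $G\otimes_\Lambda P^{\ge j}$. As $i>0$, it induces zero on the graded pieces. Lemma 2.1 gives the claim.

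**Step 2: $Q$ as a direct image.**

Let $\mathcal Z=Y\times^{\mathbf L}_{\operatorname{Spec}R}Y$, with projections $p,q$ and underlying scheme $Z=Y\times_RY$. Set
$$\mathcal K=\mathbf Lq^*G\otimes^{\mathbf L}_{\Lambda}\mathbf Lp^*F\in D_{\rm qc}(\mathcal Z),$$
where the tensor product is taken over the algebra $\Lambda\otimes_R^{\mathbf L}\mathcal O_{\mathcal Z}$. The projection formula and base change give
$$\mathbf Rq_*\mathcal K\cong G\otimes^{\mathbf L}_\Lambda\mathbf R\Gamma(Y,F)=Q.$$
This isomorphism is natural in the $\Lambda$-module object $F$. It therefore identifies $\alpha_Q$ with $\mathbf Rq_*\beta_{\mathcal K}$, where $\beta=p^*\alpha$.

We check that $\mathcal K$ is coherent. For affine opens $U=\operatorname{Spec}A$ and $U'=\operatorname{Spec}A'$ of $Y$,
$$\mathcal H^{-j}(\mathcal K)(U\times_RU')=\operatorname{Tor}^\Lambda_j\big(G(U'),F(U)\big).\tag{3.1}$$
This vanishes for $j>\operatorname{gl.dim}\Lambda$.

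Write $A$ and $A'$ as quotients of polynomial rings $B$ and $B'$ in finitely many variables over $R$. Resolve $F(U)$ by finitely generated free $\Lambda\otimes_RB$-modules, and $G(U')$ by finitely generated free right $\Lambda\otimes_RB'$-modules. Both resolutions are free over $\Lambda$. Their tensor product over $\Lambda$ is a complex of finitely generated $B\otimes_RB'$-modules. Hence (3.1) is finitely generated over $A\otimes_RA'$.

**Step 3: $\operatorname{Tr}(\alpha_Q)=\chi(N',N)\,\alpha$.**

As $Y\to\operatorname{Spec}R/\mathfrak q$ is birational, the generic fibre of $q:Z\to Y$ is
$$Y\times_R\operatorname{Spec}\kappa(\mathfrak q)=\operatorname{Spec}\kappa(\mathfrak q).$$
Its only point $\zeta$ is the generic point of the diagonal $\Delta$. Localizing (3.1) gives $\mathcal H^{-j}(\mathcal K)_\zeta=\operatorname{Tor}_j^{\Lambda_{\mathfrak q}}(N',N)$. By Proposition 2.3(2),
$$\operatorname{Tr}(\alpha_Q)=t_\beta(\mathcal K)=\chi(N',N)\,t_\beta(\mathcal O_\Delta).$$
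Finally, $\mathbf Rq_*\mathcal O_\Delta=\mathcal O_Y$, and $\beta$ acts on it as $\alpha$. So $t_\beta(\mathcal O_\Delta)=\alpha$.

Steps 1 and 3 give $\chi(N',N)\,\alpha=0$. ∎

## 4. Splitting, and the proof of Theorem A

Let $\Lambda$ be a module-finite algebra of finite global dimension over a noetherian ring $R$. A *trace* on $\Lambda$ is an $R$-linear map $\tau:\Lambda\to R$ with $\tau(ab)=\tau(ba)$.

For a finitely generated projective module $P$, a trace defines the Hattori–Stallings map
$$\tau_P:\operatorname{End}_\Lambda(P)=\operatorname{Hom}_\Lambda(P,\Lambda)\otimes_\Lambda P\to R,\qquad f\otimes x\mapsto\tau(f(x)).$$
Alternating sums extend this to a morphism $\tau_P:\mathbf R\!\operatorname{Hom}_\Lambda(P,P)\to R$ in $D(R)$ for every perfect complex $P$, and so for every finitely generated module. The construction commutes with localization of $R$. By the horseshoe lemma, it is additive on endomorphisms of short exact sequences of modules.

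**Proposition 4.1.** *Suppose $\Lambda$ has a surjective trace $\tau:\Lambda\to R$. Then $R$ is reduced and integrally closed in its total ring of fractions $K$. Moreover, $R\to\mathbf R\Gamma(Y,\mathcal O_Y)$ splits in $D(R)$ for every proper $R$-scheme $Y$ with $Y_K=\operatorname{Spec}K$.*

*Proof.* Choose $\lambda\in\Lambda$ with $\tau(\lambda)=1$, and let $\rho$ denote right multiplication by $\lambda$.

Reducedness follows by an argument of Lenzing [Len]. If $x\in R$ is nilpotent, then $x\rho$ preserves the finite filtration $(x^j\Lambda)_j$ of the left module $\Lambda$, and is zero on the quotients. By additivity, $x=\tau_\Lambda(x\rho)=0$.

Given $Y$, put $F=\Lambda\otimes_R\mathcal O_Y$ and $P=\mathbf R\Gamma(Y,F)$. Then $P$ is a perfect complex of left $\Lambda$-modules, and $\rho$ acts on it. The $\mathcal O_Y$-module structure of $F$ gives the first arrow in
$$\mathbf R\Gamma(Y,\mathcal O_Y)\to\mathbf R\!\operatorname{Hom}_\Lambda(P,P)\xrightarrow{\ \rho\circ-\ }\mathbf R\!\operatorname{Hom}_\Lambda(P,P)\xrightarrow{\ \tau_P\ }R.$$
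The composite with $R\to\mathbf R\Gamma(Y,\mathcal O_Y)$ is multiplication by $\tau_P(\rho)\in R$. We may compute this element in $K$. There $P_K=\Lambda_K$, so $\tau_P(\rho)=\tau(\lambda)=1$. This proves the splitting.

Apply this to $Y=\operatorname{Spec}R'$, for a finite extension $R\subset R'\subset K$. Then $R'/R$ is a torsion direct summand of the torsion-free module $R'$. Hence $R'=R$. ∎

**Proof of Theorem A.** Let $m=\dim_K\operatorname{End}_{\Lambda_K}(S)$. Choose an idempotent $e\in\Lambda_K$ such that $\Lambda_Ke$ is the projective cover of $S$. Then
$$\dim_KeS=\dim_K\operatorname{Hom}_{\Lambda_K}(\Lambda_Ke,S)=m.$$

(1) Take $\mathfrak q=0$, $N=\Lambda_Ke$ and $N'=\operatorname{Hom}_K(S,K)$. Then $\chi(N',N)=m$, a unit in $R$. By Theorem B, $H^i(Y,\mathcal O_Y)=0$ for $i>0$. Normality gives $H^0(Y,\mathcal O_Y)=R$.

(2) For $a\in\Lambda$, let $\tau(a)$ be the trace of $a$ on the $K$-vector space $S$. The eigenvalues of $a$ are integral over $R$, so $\tau(a)\in R$ by normality. Thus $\tau$ is a trace on $\Lambda$.

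Choose a finitely generated $\Lambda$-module $L$ with $L_K\cong\Lambda_Ke$. By construction, $\tau_L(\mathrm{id})$ lies in the ideal $\tau(\Lambda)$. Computing over $K$, it equals the trace of $e$ on $S$, which is $m$. So $\tau$ is surjective, and Proposition 4.1 applies.

(3) Let $A$ be the completion of a local ring of $R$. The algebra $\Lambda\otimes_RA$ has finite global dimension and the surjective trace $\tau\otimes1$. By Proposition 4.1, $A$ is normal.

(4) The algebra $\Lambda\otimes_RA$ is faithful over the normal domain $A\supset\mathbb Q$, so it satisfies $(*)$. As $A$ is excellent, there is a resolution $\pi:Y\to\operatorname{Spec}A$. By (1), $\mathbf R\pi_*\mathcal O_Y=A$.

Grothendieck duality now identifies the dualizing complex of $A$ with $\mathbf R\pi_*\omega_Y[\dim A]$. Grauert–Riemenschneider vanishing, $R^i\pi_*\omega_Y=0$ for $i>0$, holds for resolutions of noetherian $\mathbb Q$-schemes with dualizing complexes [Mu, Theorem A]. So the dualizing complex of $A$ lies in a single degree. Hence $A$ is Cohen–Macaulay, and so is $R$.

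(5) We may assume that $(R,\mathfrak m)$ is local, of dimension $d$. By definition [LT], $R$ is pseudo-rational if it is normal, Cohen–Macaulay and analytically unramified, and
$$H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}\big(\mathbf R\Gamma(Y,\mathcal O_Y)\big)$$
is injective for every modification with $Y$ normal. The last two conditions follow from (3) and (2).

Finally, the surjection $\tau$ makes $R$ a direct summand of the $R$-module $\Lambda$. So $R$ is Cohen–Macaulay if $\Lambda$ is maximal Cohen–Macaulay. ∎

## 5. Proof of Corollary C

(1) Let $\Lambda$ be the given algebra and $\mathfrak q$ a minimal prime of $R$. Then $\Lambda_{\mathfrak q}$ is nonzero of finite length, and
$$\chi(\Lambda_{\mathfrak q},\Lambda_{\mathfrak q})=\operatorname{length}_{R_{\mathfrak q}}\Lambda_{\mathfrak q}>0.$$
Apply Theorem B to a resolution of the normalization of $R/\mathfrak q$.

(2) Let $\Lambda=\operatorname{End}_R(M)$, and let $\mathfrak q$ be a height two prime with $R_{\mathfrak q}$ singular. By Theorem B, it suffices to show that $\chi$ is not identically zero at $\mathfrak q$.

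Completion changes neither the finite length modules nor their Tor groups. So we replace $R$ by $\widehat{R_{\mathfrak q}}$. This ring is normal by Theorem A(3), and $M$ remains torsion-free. It has a resolution by [Li2], so it is a rational surface singularity by Theorem A(1). Hence $\operatorname{Cl}(R)$ is finite [Li1, Proposition 17.1].

Let $M_1,\dots,M_r$ be the pairwise non-isomorphic indecomposable summands of $M$. The group $G_0(\Lambda)=K_0(\Lambda)$ is free, with basis the projective modules $\operatorname{Hom}_R(M_j,M)$. For simple right modules $N'$, the functionals $\chi(N',-)$ are defined on all of $G_0(\Lambda)$. They are positive multiples of the dual basis.

Suppose that $\chi$ vanishes on all pairs of finite length modules. Then every finite length left module has class zero in $G_0(\Lambda)$. The module $M$ is locally free on the punctured spectrum $U$. Localization and Morita equivalence therefore give
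$$\mathbb Z^r=G_0(\Lambda)\cong G_0(\Lambda|_U)\cong G_0(U)\cong\mathbb Z\oplus\operatorname{Cl}(R).$$
Thus $r=1$.

The $R$-rank of every finitely generated $\Lambda$-module is now divisible by the rank of $\operatorname{Hom}_R(M_1,M)$. Applied to the $\Lambda$-module $M$, this gives $\operatorname{rank}M_1=1$. By normality, $\operatorname{End}_R(M_1)=R$, so $\Lambda$ is a matrix ring over $R$. Then $R$ is regular, a contradiction. ∎

**Examples.** Work over $\mathbb C$ and put $h=z_1^3+z_2^3+z_3^3$. The cone $C=\{h=0\}$ is normal and does not have rational singularities.

*The fourfold $xy=h^2$.* The projection to the $(z_2,z_3)$-plane is flat, and its fibres have only singularities of type $A$. So the fourfold has rational singularities by [El]. Its singular locus is $C$, in codimension two. By Corollary C(2), no torsion-free module gives an NCR.

*The fivefold $xy=t^2-h^2$.* Its singular locus is again $C$, now in codimension three. Blowing up $(x,t-h)$ gives a small projective resolution with fibres of dimension at most one. So the fivefold has a noncommutative crepant resolution [VdB, §2.1]. Hence Corollary C(2) does not extend to codimension three.

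## 6. Proof of Theorem D

For a $k$-vector space $V$, put $\Gamma(V)=(V^{\otimes d})^{\mathfrak S_d}$. Write $X=\operatorname{Spec}A$ and $E=k^d$, and set
$$B=A\otimes\operatorname{End}_k(E),\qquad R=\Gamma(A),\qquad M=\Gamma(A\otimes E),\qquad\Lambda=\Gamma(B).$$
Then $\operatorname{Spec}R=X^d/\mathfrak S_d$.

The natural map $\Lambda\to\operatorname{End}_R(M)$ is a map of reflexive $R$-modules. By Galois descent, it is an isomorphism over the locus where $\mathfrak S_d$ acts freely. The complement of that locus has codimension at least two. Hence $\Lambda=\operatorname{End}_R(M)$. It remains to bound the projective dimensions of the simple $\Lambda$-modules.

**Reduction to Schur algebras.** Fix a maximal ideal $\mathfrak m$ of $R$, that is, an effective zero-cycle of degree $d$ on $X$. Let $I\subset A$ be the radical ideal of its support, which consists of $r\le d$ points. Put $\bar B=B/IB$ and $\bar\Lambda=\Gamma(\bar B)$.

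The map $\Lambda\to\bar\Lambda$ is surjective, because $B\to\bar B$ splits $k$-linearly. Its kernel is $J=\Lambda\cap\mathfrak aB^{\otimes d}$, where $\mathfrak a=\ker(A^{\otimes d}\to(A/I)^{\otimes d})$. The zero set of $\mathfrak a$ contains the fibre over $\mathfrak m$, so a power of $\mathfrak a$ lies in $\mathfrak mA^{\otimes d}$. By Artin–Rees, a power of $J$ lies in $\mathfrak m\Lambda$. Thus every simple $\Lambda$-module annihilated by $\mathfrak m$ is a $\bar\Lambda$-module.

We have
$$\bar\Lambda=\prod_{d_1+\dots+d_r=d}S(d,d_1)\otimes\dots\otimes S(d,d_r),$$
where $S(d,c)=(\operatorname{End}_k(E)^{\otimes c})^{\mathfrak S_c}$ is the classical Schur algebra. Schur algebras have finite global dimension [AB, Do]. Since $k$ is algebraically closed, so does $\bar\Lambda$. Only finitely many algebras $\bar\Lambda$ occur as $\mathfrak m$ varies. So it suffices to prove $\operatorname{pd}_\Lambda\bar\Lambda\le dn$.

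**$\Gamma$ sends finitely generated projective $B$-modules to projective $\Lambda$-modules.** It is enough to treat $B^s\cong(A\otimes E)^{\oplus sd}$. The module $\Gamma(B^s)$ is the direct sum of the modules
$$\big((A\otimes E)^{\otimes d}\big)^{\mathfrak S_\mu},$$
where $\mu$ runs over the compositions of $d$ into $sd$ nonnegative parts and $\mathfrak S_\mu$ is the Young subgroup. Each $\mu$ has at most $d$ nonzero parts. So each of these modules already occurs for $s=1$, as a summand of $\Gamma(B)=\Lambda$.

**A finite resolution of $\bar\Lambda$.** We use the simplicial method of Dold and Puppe [DP]. Since $A$ is regular of dimension $n$, the module $\bar B$ has a resolution of length at most $n$ by finitely generated projective $B$-modules. Let $L_\bullet$ be the corresponding simplicial $B$-module.

The map $L_\bullet\to\bar B$ is a homotopy equivalence of simplicial vector spaces. Any functor applied degreewise preserves simplicial homotopies, so $\Gamma(L_\bullet)\to\bar\Lambda$ is also one. The normalized complex of $\Gamma(L_\bullet)$ is therefore a resolution of $\bar\Lambda$. Its terms are summands of the modules $\Gamma(L_j)$, so they are projective.

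This complex is a subcomplex of the normalized complex of $L_\bullet^{\otimes d}$. The latter vanishes in degrees greater than $dn$, because $L_\bullet$ is $n$-skeletal. This proves $\operatorname{pd}_\Lambda\bar\Lambda\le dn$, so $\Lambda$ is an NCR.

For the last assertion, take $X=\mathbb A^n$ and $0<\operatorname{char}k\le d$. Kemper [Ke] proved that if the characteristic divides the order of a finite group, then the invariant ring of sufficiently many copies of a faithful representation is not Cohen–Macaulay. So $R$ is not Cohen–Macaulay for large $n$. ∎

## 7. Proof of Theorem E

For a modification $a:V\to X$ with $X$ regular, put
$$\theta_a=\theta_{a,\mathcal O_V}:\mathbf Ra_*\mathcal O_V\to\mathcal O_X .$$
Then $\theta_a\circ a^*=\mathrm{id}_{\mathcal O_X}$, as one checks at the generic point.

**Lemma 7.1.** *For every bounded complex $P$ of vector bundles on $V$,*
$$\theta_{a,P}=\theta_a\circ\mathbf Ra_*(\operatorname{tr}_P),$$
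*where $\operatorname{tr}_P:\mathcal End(P)\to\mathcal O_V$ is the alternating sum of the traces.*

*Proof.* Let $\delta_P$ be the difference of the two sides. It vanishes at the generic point. If $P$ lies in a single degree, then $\delta_P=0$ by Lemma 2.2.

In general, let $\mathcal E=\mathcal End(P)$, and let $\mathcal E^{\ge0}$ be the subcomplex of terms in nonnegative degrees. This subcomplex preserves the filtration $(P^{\ge j})_j$. It acts on the graded pieces through $\mathcal E^{\ge0}\to\mathcal E^0=\bigoplus_j\mathcal End(P^j)$.

So $\mathbf Ra_*\mathcal E^{\ge0}$ acts on the filtered object $\mathbf Ra_*P$. By Lemma 2.1, the restriction of $\delta_P$ to $\mathbf Ra_*\mathcal E^{\ge0}$ factors through $\sum_j\delta_{P^j[-j]}$, which is zero.

Hence $\delta_P$ factors through a morphism $\mathbf Ra_*(\mathcal E/\mathcal E^{\ge0})\to\mathcal O_X$. The complex $\mathcal E/\mathcal E^{\ge0}$ lies in negative degrees, so this morphism vanishes at the generic point. It is zero by Lemma 2.2. ∎

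Let $a:V\to X$ and $b:V\to Y$ be the given modifications. We show that $\theta_b\circ a^*$ induces an isomorphism $\mathbf Rf_*\mathcal O_X\to\mathbf Rg_*\mathcal O_Y$. This map is compatible with restriction to open subsets of $T$. So it suffices to show that
$$\theta_ba^*:H^i(X,\mathcal O_X)\to H^i(Y,\mathcal O_Y)$$
is bijective.

Let $\beta\in H^i(V,\mathcal O_V)$, and let $\varphi$ be its action on the perfect complex $Q=\mathbf Rb_*\mathcal O_V$. Then $\theta_b(\beta)=\operatorname{Tr}(\varphi)$. Represent $Q$ by a bounded complex of vector bundles. Traces commute with pullback, so Lemma 7.1 for $P=\mathbf Lb^*Q$ gives
$$\theta_ab^*\theta_b(\beta)=\operatorname{Tr}(\mathbf Ra_*\mathbf Lb^*\varphi).\tag{7.1}$$

Let $\mathcal Z=V\times_Y^{\mathbf L}V$, with projections $p,q$. Since $Y$ is regular, $b$ has finite Tor-dimension, so $\mathcal O_{\mathcal Z}$ is coherent in the sense of Section 2. Base change gives $\mathbf Lb^*Q=\mathbf Rq_*\mathcal O_{\mathcal Z}$, and identifies $\mathbf Lb^*\varphi$ with the action of $p^*\beta$. Hence the right side of (7.1) is $t_{p^*\beta}(\mathcal O_{\mathcal Z})$, formed with respect to $aq:\mathcal Z\to X$.

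The generic fibre of $aq$ is the generic point of the diagonal $\Delta\cong V$, and $\mathcal O_{\mathcal Z}$ has multiplicity one there. By Proposition 2.3(2),
$$\theta_ab^*\theta_b(\beta)=t_{p^*\beta}(\mathcal O_\Delta)=\theta_a(\beta).$$
Therefore $(\theta_ab^*)(\theta_ba^*)=\theta_aa^*=\mathrm{id}$. By symmetry, the other composite is also the identity. ∎
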